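\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[The sharp threshold on finite abelian groups]{The sharp threshold for the third Gowers-Host-Kra norm and for Lieb's inequality on finite abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite abelian group and $f:G\to\mathbb{C}$. Then $\|f\|_{U^3}\leq\|f\|_2$, and the extremizers are the quadratic phases on cosets, also called stabilizer states. Eisner and Tao showed that a bounded function on a cyclic group still correlates with a quadratic phase if $\|f\|_{U^3}/\|f\|_\infty$ exceeds $2^{-1/8}$. We prove that $2^{-1/8}$ is the exact threshold for the ratio $\|f\|_{U^3}/\|f\|_2$, uniformly over all finite abelian groups. This is the case $p=4$ of a theorem on the $L^p$ norm of the short-time Fourier transform: for every $p\in[1,\infty)$, $p\neq2$, the threshold for correlation with a stabilizer state is Lieb's constant $(2/p)^{1/p}$ for the real line. The case $p=1$ says that a Wigner function of $L^1$ norm less than $2$ forces such correlation. We prove this on $\R^n$ as well, with Gaussians in place of stabilizer states.
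\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent Let $G$ be a finite abelian group with counting measure. Its phase space is $\Xi=G\times\hat G$, with the measure $\mu$ that gives each point mass $1/|G|$. For $f,g\in\ell^2(G)$ and $z=(x,\xi)\in\Xi$, the short-time Fourier transform is defined by
\[
V(f,g)(z)=\langle f,D(z)g\rangle,\qquad D(x,\xi)g(t)=\xi(t)g(t-x).
\]
It is related to the third Gowers-Host-Kra norm by
\begin{equation}\label{U3}
\|f\|_{U^3}^8=\sum_{x\in G}\big\|f\,\overline{f(\cdot-x)}\big\|_{U^2}^4=\|V(f,f)\|_4^4 .
\end{equation}
If $f,g$ are unit vectors, then $\|V(f,g)\|_2=1$ and $|V(f,g)|\leq1$. Hence
\begin{equation}\label{trivial}
\|V(f,g)\|_p\leq1\quad(p>2),\qquad \|V(f,g)\|_p\geq1\quad(p<2).
\end{equation}
Equality holds if $f=g$ is a \emph{stabilizer state}, that is, a function
\[
|H|^{-1/2}\,1_{x_0+H}(x)\,e^{2\pi iP(x-x_0)},
\]
with $H$ a subgroup and $P:H\to\R/\Z$ a polynomial of degree at most $2$. See \cite{ET,Nic} for the cases of equality. We write
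\[
F(f)=\max\{|\langle f,s\rangle|^2: s\text{ is a stabilizer state}\}.
\]
On the real line, Lieb \cite{Lieb} showed that the constant $1$ in \eqref{trivial} improves to the value attained by Gaussians,
\[
\Lambda_p=(2/p)^{1/p},\qquad 1\leq p<\infty .
\]

\noindent Eisner and Tao \cite{ET} proved that near extremizers of $\|f\|_{U^3}\leq\|f\|_2$ are close to multiples of stabilizer states. They then asked how far the norm can drop before all correlation with polynomial phases is lost. For totally ergodic systems they found the exact threshold $2^{-1/8}$. Among groups they treated the cyclic ones, where they showed that $\|f\|_{U^3}\geq(2^{-1/8}+\epsilon)\|f\|_\infty$ is sufficient (with normalized measure). The inverse theorem of Jamneshan and Tao \cite{JT} covers all finite abelian groups, but it concerns bounded functions, and it produces nilsequences or local quadratic phases. For $G=\mathbb{F}_2^n$ there is no threshold: any lower bound for $\|f\|_{U^3}/\|f\|_2$ gives one for $F(f)$ \cite{ABD,BDH,MT}. To our knowledge the threshold has remained open for general groups, and for the critical $L^2$ normalization even for cyclic groups. We determine it, for all exponents.

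\begin{theorem}\label{main}
Let $1\leq p<\infty$, $p\neq2$. For every $\epsilon>0$ there exists $c=c(p,\epsilon)>0$ with the following property. Let $G$ be a finite abelian group and let $f,g\in\ell^2(G)$ be unit vectors such that
\[
\|V(f,g)\|_p\geq\Lambda_p+\epsilon\quad\text{if }p>2,\qquad
\|V(f,g)\|_p\leq\Lambda_p-\epsilon\quad\text{if }p<2.
\]
Then $F(f)\geq c$. The constant $\Lambda_p$ is best possible, already for $f=g$ and groups of prime order.
\end{theorem}

\noindent The first assertion is equivalent to the following statement on sequences.

\begin{theorem}\label{seq}
Let $f_j,g_j$ be unit vectors on finite abelian groups $G_j$, and suppose $F(f_j)\to0$. Then
\[
\limsup_j\|V(f_j,g_j)\|_p\leq\Lambda_p\quad(2<p<\infty),\qquad
\liminf_j\|V(f_j,g_j)\|_p\geq\Lambda_p\quad(1\leq p<2).
\]
\end{theorem}

\noindent The ratio $\|f\|_{U^3}/\|f\|_2$ does not depend on the normalization of Haar measure. So \eqref{U3} and the case $p=4$ give the answer to the question above.

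\begin{corollary}\label{corU3}
Let $G$ be a finite abelian group and $\|f\|_{U^3}\geq(2^{-1/8}+\epsilon)\|f\|_2$. Then there is a quadratic phase $s$ on a coset such that $|\langle f,s\rangle|\geq c(\epsilon)\|f\|_2\|s\|_2$. The constant $2^{-1/8}$ is best possible.
\end{corollary}

\noindent The case $p=1$ concerns Hudson's theorem \cite{Hud}. If $|G|$ is odd, the Wigner function of a unit vector $f$ is $W_f(x,\xi)=|G|^{-1}\sum_yf(x+y)\overline{f(x-y)\xi(2y)}$, and
\[
\cN(f):=\sum_{z\in\Xi}|W_f(z)|=\|V(f,\tilde f)\|_1,\qquad\tilde f(x)=f(-x).
\]
For $G=(\Z/d\Z)^n$, Gross \cite{Gross} proved that $\cN(f)=1$ only for stabilizer states. Gross, Nezami and Walter \cite{GNW} proved that $1-F(f)\leq Cd^2(\cN(f)-1)$, which has content when $\cN(f)-1$ is at most of order $d^{-2}$. We remove the dependence on $d$, and obtain the optimal exponent and the optimal range.

\begin{corollary}\label{corH}
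There are absolute constants $c,C>0$ such that, for every abelian group of odd order and every unit vector $f$ with $\cN(f)<2$,
\[
1-F(f)\leq C(\cN(f)-1)^2,\qquad F(f)\geq c\,(2-\cN(f))^C .
\]
Neither the exponent $2$ in the first estimate nor the number $2$ in the second can be increased.
\end{corollary}

\noindent The threshold $2$ is also correct in Hudson's original setting. On $\R^n$ define $V$ in the same way, with the characters $e^{2\pi i\xi\cdot t}$ and Lebesgue measure on $\R^{2n}$. The Wigner function of a unit vector then has $L^1$ norm $2^{-n}\|V(f,\tilde f)\|_1\geq1$. By a Gaussian we mean a square integrable exponential of a complex quadratic polynomial.

\begin{theorem}\label{euc}
Let $n\geq1$ and $\epsilon>0$. If $f,g\in L^2(\R^n)$ are unit vectors with $\|V(f,g)\|_1\leq2^{n+1}-\epsilon$, then $|\langle f,\gamma\rangle|\geq c(n,\epsilon)>0$ for some unit Gaussian $\gamma$. The constant $2^{n+1}$ is best possible, already for $g=\tilde f$.
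\end{theorem}

\noindent The examples at the threshold are the grid states of Gottesman, Kitaev and Preskill \cite{GKP}, whose Wigner negativity is studied in \cite{GFF}. Thus no sequence that is asymptotically orthogonal to all Gaussians has less negativity in the limit.\\

\noindent Our plan comes from Neuman's work \cite{Neu} on near extremizers of the Gowers-Host-Kra norms on $\R^n$, which builds on \cite{ET} and on Christ \cite{Chr}. There, the multiplicative derivative reduces the problem to Young's convolution inequality. A single scale is isolated, an inverse theorem is applied to super-level sets, and extra coordinates are removed by taking norms along fibers. We use these steps far from the extremal value, with Freiman's theorem as the inverse theorem. The new point is that the Euclidean coordinate is not given in advance. We show that when $F(f_j)\to0$, a copy of the Schr\"odinger representation of $\R^2$ must appear in the limit. Taking norms along its fibers then brings in the sharp Young inequality on $\R$, and with it $\Lambda_p$.

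The proof has two parts. Section \ref{short} is a short, effective proof for $p=1$. Sections \ref{loc} to \ref{concl} treat the other exponents with an ultraproduct, in the spirit of \cite{Hru,BGT}, and give no explicit $c(p,\epsilon)$. Section \ref{ext} proves Theorem \ref{euc}. We do not address the threshold for $U^k$ with $k\geq4$.

\section{Basics}

\noindent Inner products are linear in the first variable. The unit circle is $\T$, and $\E$ denotes an average. Unless stated otherwise, $f,g$ are unit vectors,
\[
u=|V(f,g)|,\qquad r=|V(f,f)|^2,
\]
and integrals and convolutions on $\Xi$ are taken with respect to $\mu$.\\

\noindent\textbf{Orthogonality relations:} \cite{Gro} The product $D(z)D(z')$ is a unimodular multiple of $D(z+z')$, and
\[
D(z)D(z')=\omega(z,z')D(z')D(z)
\]
for a nondegenerate alternating bicharacter $\omega$. Moyal's identity is
\begin{equation}\label{moyal}
\int V(f,g)\overline{V(h,k)}\,d\mu=\langle f,h\rangle\langle k,g\rangle .
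\end{equation}
The choices $(h,k)=(D(y)f,D(y)g)$ and $(h,k)=(D(z)g,D(z')^*f)$ give, respectively,
\begin{align}
\int u(z)^2\omega(z,y)\,d\mu(z)&=V(f,f)(y)\overline{V(g,g)(y)},\label{ft}\\
u(z)u(z')&\leq(u*u)(z+z').\label{conv}
\end{align}
The Fourier transform in \eqref{ft} is unitary on $L^2(\mu)$, and it fixes $r$. Therefore
\begin{equation}\label{planch}
\int u^4\,d\mu\leq\|r\|_2=\|f\|_{U^3}^4,\qquad\|r*r\|_2^2=\int r^4\,d\mu .
\end{equation}

\noindent\textbf{Isotropic subgroups:} A subgroup $I\leq\Xi$ is isotropic if it is contained in its $\omega$-annihilator $I^\perp$. The operators $D(y)$, $y\in I$, then commute. Any two of their joint eigenvalues differ by a character, so we may index the joint eigenspaces by $\hat I$, written additively. Write $f=\sum_\chi f_\chi$ accordingly. The operator $D(z)$ shifts the index by $\bar z=\omega(\cdot,z)|_I$, and $z\mapsto\bar z$ maps onto $\hat I$ with kernel $I^\perp$. For $y\in I$,
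\begin{equation}\label{slice}
u(z+y)=\Big|\sum_\chi\overline{\chi(y)}\,\langle f_\chi,D(z)g_{\chi-\bar z}\rangle\Big| .
\end{equation}
By Parseval's identity,
\begin{equation}\label{parseval}
\E_{z+I}\,u^2\leq m(\bar z):=\sum_\chi\|f_\chi\|^2\|g_{\chi-\bar z}\|^2,\qquad\sum_{\chi\in\hat I}m(\chi)=1 .
\end{equation}

We use the following result of \cite{ET}: a unit vector $f$ has $\|f\|_{U^3}=1$ exactly when it is a stabilizer state, and $F(f)\to1$ as $\|f\|_{U^3}\to1$, uniformly in $G$. A maximal isotropic subgroup $M$ equals $M^\perp$, so $\mu(M)=1$ and its joint eigenspaces are lines. Since $0\leq r\leq1$ and $\int r=1$, we have $\|f\|_{U^3}=1$ exactly when $r=1_M$ for such an $M$. So the stabilizer states are the unit vectors in these lines. Now \eqref{parseval}, applied to some $M\supset I$, gives
\begin{equation}\label{iso}
\int_{z+I}u^2\,d\mu\leq F(f)\qquad\text{for every isotropic }I .
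\end{equation}

Let $H\leq\Xi$ be any subgroup and $I=H\cap H^\perp$. Then
\begin{equation}\label{radical}
\E_{z+H}\,u^2\leq[H:I]^{-1/2}.
\end{equation}
Indeed, the left side is $\langle\Phi f,f\rangle$, where $\Phi$ is the average of the projections onto the vectors $D(y)g$, $y\in z+H$. This positive operator has trace one and commutes with $D(H)$. On each of its eigenspaces, operators $D(h)$ from distinct cosets of $I$ are linearly independent, because conjugation by $D(H)$ multiplies them by distinct characters. So each eigenspace has dimension at least $[H:I]^{1/2}$, which proves \eqref{radical}.\\

\noindent\textbf{Facts about coset progressions:} A coset progression of rank $s$ is a set
\begin{equation}\label{prog}
X=z_0+H+\varphi(B\cap\Z^s),\qquad\varphi(x)=\sum_{i=1}^sx_iv_i,\qquad B=\prod_{i=1}^s[-N_i,N_i],
\end{equation}
with $H$ a finite subgroup and $N_i$ positive integers. We call it $T$-proper if $\varphi(x)\notin H$ for all nonzero $x\in TB\cap\Z^s$. We quote four results, in which $A$ is a finite subset of an abelian group.
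\begin{enumerate}
\item (Balog-Szemer\'edi-Gowers \cite{TV}) If $a_1+a_2=a_3+a_4$ has at least $|A|^3/K$ solutions in $A$, then some $A'\subset A$ has $|A'|\geq c_K|A|$ and $|A'+A'|\leq C_K|A'|$.
\item (Green-Ruzsa \cite{GR}) If $|A+A|\leq K|A|$, then $A$ lies in a coset progression of rank at most $C_K$ and size at most $C_K|A|$.
\item (Green-Tao \cite{GT}) If $A\subset\prod_{i=1}^s\{1,\dots,L_i\}$, then $|A+A|\geq2^s|A|-\prod(2L_i)+\prod(2L_i-1)$.
\item (Discrete John theorem \cite{TV}) The lattice points of a symmetric convex body $B'\subset\R^s$ lie in a symmetric progression of lattice points that has rank at most $s$ and is contained in $C_sB'$.
\end{enumerate}
The next lemma is the usual rank reduction.

\begin{lemma}\label{reduce}
If $X$ is not $T$-proper, then it lies in a coset progression of smaller rank and of size at most $C_{s,T}|X|$.
\end{lemma}

\begin{proof}
Let $0\neq x\in TB\cap\Z^s$ with $\varphi(x)\in H$, and write $x$ as a positive multiple of a primitive vector $x'$. The subgroup $H'=H+\Z\varphi(x')$ lies in $H+\varphi(TB\cap\Z^s)$. Apply (4) to the images of $B$ and $\Z^s$ in $\R^s/\R x'$, and lift the generators. With $H'$, this gives a coset progression $X'\supset X$ of rank at most $s-1$. Each point of the progression in (4) lifts to a lattice point of $C_sB+[0,1]x'$. Hence $X'\subset z_0+H+\varphi((C_s+2T)B\cap\Z^s)$, and this set is covered by $C_{s,T}$ translates of $X$.
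\end{proof}

\noindent Progressions of rank one already force correlation, because $\omega$ is trivial on cyclic subgroups.

\begin{lemma}\label{rankone}
Let $X\subset\Xi$ be a coset progression of rank at most one, with $\int_Xu^2\,d\mu\geq\eta>0$ and $\mu(X)\leq1/\eta$. Then $F(f)\geq\eta^{11}/4$.
\end{lemma}

\begin{proof}
Write $X=z_0+H+\{xv:|x|\leq N\}$ and $I=H\cap H^\perp$. Since $\E_Xu^2\geq\eta^2$, \eqref{radical} gives $[H:I]\leq\eta^{-4}$. So $u^2$ has mass at least $\eta^5$ on a subset $z_1+I+\{xv:|x|\leq N\}$ of $X$. The cosets of $I$ in it on which $u^2$ has average less than $\eta^6/2$ carry mass at most $\eta^5/2$. On the remaining cosets, $\bar z$ takes at most $2\eta^{-6}$ values, by \eqref{parseval}. So one coset of $J=(I+\Z v)\cap I^\perp$ carries mass at least $\eta^{11}/4$. As $J/I$ is cyclic and $J\subset I^\perp$, the group $J$ is isotropic. Apply \eqref{iso}.
\end{proof}

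\section{A short proof of Theorem \ref{main} for $p=1$}\label{short}

\subsection{Control of super-level sets}

\begin{lemma}\label{level}
Let $0<\epsilon\leq1\leq K$ and $\|u\|_1^2\leq K-\epsilon$. Put $\tau=\epsilon/(6K^{3/2})$. For some $t\geq\tau$, the set $A=\{u>t\}$ satisfies
\[
\tau\leq\mu(A)\leq\tau^{-2},\qquad\mu(A+A)\leq(K-\epsilon/2)\mu(A).
\]
\end{lemma}

\begin{proof}
Let $A_t=\{u>t\}$. By \eqref{conv}, $A_t+A_t\subset\{u*u>t^2\}$. Hence
\[
\int_0^12t\,\mu(A_t+A_t)\,dt\leq K-\epsilon,\qquad\int_0^12t\,\mu(A_t)\,dt=1 .
\]
The levels with $t<\tau$ or $\mu(A_t)<\tau$ contribute at most $2\tau\sqrt K+\tau\leq\epsilon/(2K)$ to the second integral. Since $(K-\epsilon/2)(1-\epsilon/(2K))\geq K-\epsilon$, one of the other levels has the required doubling. Finally $\mu(A_t)\leq t^{-2}$.
\end{proof}

\noindent The following is the argument of Green and Tao \cite{GT} for the Freiman-Bilu theorem, with a finite subgroup carried along. Compare \cite{EGM} on doubling less than $4$.

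\begin{lemma}\label{bilu}
Let $m\geq1$ be an integer, and let $A$ be a nonempty finite subset of an abelian group with $|A+A|\leq(2^{m+1}-\epsilon)|A|$. Then $A$ lies in a $4$-proper coset progression $X$ of rank at most $C_m$ and size at most $C_m|A|$, in which at most $m$ of the $N_i$ exceed $C_m/\epsilon$.
\end{lemma}

\begin{proof}
Fact (2) and Lemma \ref{reduce} provide $X$. Suppose $N_1,\dots,N_{m+1}>N_*$. Let $a(x)$ count the points of $A$ whose first $m+1$ coordinates equal $x$, and let $E_l=\{a\geq l\}$. By properness, points of $A+A$ have well-defined coordinates, and at least $l$ of them lie over each point of $E_l+E_l$. The set $E_l$ is empty for $l>|X|/\prod_{i\leq m+1}(2N_i+1)$. So fact (3) gives
\[
|A+A|\geq\sum_{l\geq1}|E_l+E_l|\geq2^{m+1}|A|-C_m|X|/N_* .
\]
Hence $N_*\leq C_m/\epsilon$.
\end{proof}

\noindent Now suppose $\|u\|_1\leq2-\epsilon$. Take $A$ from Lemma \ref{level} with $K=4$, and apply Lemma \ref{bilu} with $m=1$. Fixing the short coordinates, we cover $A$ by $C\epsilon^{-C}$ coset progressions of rank at most one, each of measure at most $C\epsilon^{-2}$. On one of them $u^2$ has mass at least $c\epsilon^C$. By Lemma \ref{rankone},
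\begin{equation}\label{poly}
F(f)\geq c\epsilon^C
\end{equation}
with absolute constants. This is the first assertion of Theorem \ref{main} for $p=1$. \qed

\subsection{Proof of Corollary \ref{corH}}

The second estimate is \eqref{poly}; its sharpness is shown in Subsection \ref{sharp}. For the first, write $\cN=\cN(f)$, $F=F(f)$ and $g=\tilde f$. Choose a maximal isotropic $M$ with $\max_\chi\|f_\chi\|^2=F$. Reflection conjugates $D(z)$ to $D(-z)$, so it permutes the eigenlines of $M$, and $\max_\chi\|g_\chi\|^2=F$ too. The $L^1$ norm of a function on $M$ dominates its Fourier coefficients, so \eqref{slice} gives $\E_{z+M}\,u\geq\max_\chi\|f_\chi\|\|g_{\chi-\bar z}\|$. Summing over the cosets of $M$,
\[
\cN\geq\sqrt F\sum_\chi\|f_\chi\|\geq F+\sqrt{F(1-F)} .
\]
Thus $\cN-1\geq\sqrt{1-F}\,(\sqrt F-\sqrt{1-F})$. By H\"older's inequality and \eqref{planch}, $\|f\|_{U^3}^4\geq\cN^{-2}$. So the quoted result of \cite{ET} gives an absolute $\delta_0>0$ such that $F\geq9/10$ when $\cN\leq1+\delta_0$. In that case $1-F\leq4(\cN-1)^2$. Otherwise the estimate is trivial.

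For $f=\sqrt{1-t^2}\,1_{\{0\}}+t\,1_{\{x\}}$, with $x\neq0$ and $t>0$ small, we have $1-F=t^2$ and $\cN\leq\|f\|_1^2\leq1+2t$. So the exponent is optimal. \qed

\section{Localization around a single progression}\label{loc}

\subsection{Set-up}

In Sections \ref{loc} and \ref{prod} we assume $1<p<\infty$, $p\neq2$, and consider unit vectors $f_j,g_j$ such that $F(f_j)\to0$ and
\begin{equation}\label{hyp}
\inf_j\|V(f_j,g_j)\|_p>0\quad\text{if }p>2,\qquad\sup_j\|V(f_j,g_j)\|_p<\infty\quad\text{if }p<2 .
\end{equation}
Fix a nonprincipal ultrafilter. Limits and the symbols $o,O$ refer to it, and ``for most $j$'' means for all $j$ in one of its members. We usually suppress $j$.

Let $\cH$ be the ultraproduct of the spaces $\ell^2(G_j)$. It consists of bounded sequences, modulo null sequences, with $\langle h,k\rangle=\lim\langle h_j,k_j\rangle$. Let $\Xi_\infty$ be the ultraproduct of the groups $\Xi_j$. Each $z\in\Xi_\infty$ defines a unitary operator $D(z)$ on $\cH$. We call a closed subspace \emph{invariant} if all these operators preserve it.

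The Loeb measure $\mu$ on $\Xi_\infty$ \cite{Loeb} is the Carath\'eodory extension of the premeasure that gives the ultraproduct of sets $A_j$ the mass $\lim\mu(A_j)$. It is translation invariant. On ultraproduct sets of finite measure, integrals of uniformly bounded functions pass to the limit. For $h,k\in\cH$ put $V(h,k)(z)=\langle h,D(z)k\rangle$. Restricting to the sets $\{|V(h_j,k_j)|>t\}$ and letting $t\to0$, we see that $V(h,k)$ has $\sigma$-finite support and
\begin{equation}\label{bessel}
\|V(h,k)\|_2\leq\|h\|\|k\|,\qquad\|V(h,k)\|_p\leq\lim\|V(h_j,k_j)\|_p .
\end{equation}
If $p>2$ the second inequality is an equality, since the values below $t$ contribute $O(t^{p-2})$ to the $p$th power.

\subsection{A proper progression}

\begin{proposition}\label{localize}
There are coset progressions $X\subset\Xi_j$ as in \eqref{prog}, of a fixed rank $s\geq2$, such that
\begin{equation}\label{adm}
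\lim\mu(X)<\infty,\qquad\lim\int_Xr\,d\mu>0 .
\end{equation}
Moreover, $N_i\to\infty$ for each $i$, and for each $T$ the progression $X$ is $T$-proper for most $j$.
\end{proposition}

\begin{proof}
Constants in this proof are independent of $j$. The integral $\int_{\{u>t\}}u^2$ is at least $\int u^p-t^{p-2}$ if $p>2$, and at least $1-t^{2-p}\int u^p$ if $p<2$. So \eqref{hyp} gives $\int u^4\geq c$. Since $r\,d\mu$ is a probability measure, \eqref{planch} yields
\[
\|r*r\|_2^2=\int r^4\geq\Big(\int r^2\Big)^3\geq c .
\]
Let $A=\{r>t\}$. Then $\mu(A)\leq1/t$ and $\|r1_{A^c}\|_2\leq\sqrt t$, so $\|r*r\|_2\leq\|1_A*1_A\|_2+2\sqrt t$. For a small fixed $t$, the set $A$ therefore has at least $c|G|^3$ additive quadruples, and $c|G|\leq|A|\leq C|G|$. Facts (1) and (2) give progressions of bounded rank that satisfy \eqref{adm}.

Among all sequences satisfying \eqref{adm}, take one of least rank $s$. If some $N_i$ were bounded, $X$ would be a union of boundedly many progressions of smaller rank, and one of them would satisfy \eqref{adm}. Properness follows from minimality and Lemma \ref{reduce}. Lemma \ref{rankone}, with $g=f$, shows that $s\geq2$.
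\end{proof}

\section{Production of a Euclidean coordinate}\label{prod}

\subsection{Preparation}

For sequences $v\in\Xi_j$, $N\to\infty$ and $\lambda\in\T$, define the closed subspace
\[
E(v,N,\lambda)=\{e\in\cH:(\bar\lambda D(v))^xe=e\text{ for every integer sequence }x=o(N)\}.
\]
On it, $t\mapsto(\bar\lambda D(v))^{\lfloor tN\rfloor}$ is a one-parameter unitary group. This group is strongly continuous. Otherwise some $e$ would be moved by a fixed amount at arbitrarily small times, and a diagonal choice would produce a sequence $x=o(N)$ that moves $e$.

\begin{lemma}\label{freq}
If a unit vector $e\in\cH$ is an eigenvector of $D(v)^x$ for every $x=o(N)$, then $e\in E(v,N,\lambda)$ for some $\lambda$.
\end{lemma}

\begin{proof}
Let $\nu$ be the spectral measure on $\T$ of the unit vector $e_j$ for $D(v_j)$. Take any sequence $K\to\infty$ and put $M=\lceil N/K\rceil=o(N)$. By hypothesis,
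\[
\iint\E_{0\leq x<M}(\alpha\bar\beta)^x\,d\nu(\alpha)\,d\nu(\beta)=\E_{0\leq x<M}|\langle D(v)^xe_j,e_j\rangle|^2\to1 .
\]
The integrand has modulus at most $\min(1,2/(M|\alpha-\beta|))$. Hence
\begin{equation}\label{tight}
(\nu\times\nu)\{|\alpha-\beta|\geq4K/N\}\to0 .
\end{equation}
As $K$ was arbitrary, the least $K_0$ with $(\nu\times\nu)\{|\alpha-\beta|\leq K_0/N\}\geq1/2$ is bounded. Choose $\lambda$ with $\nu\{|\alpha-\lambda|\leq K_0/N\}\geq1/2$. Then \eqref{tight} gives $\nu\{|\alpha-\lambda|\geq5K/N\}\to0$ for every $K\to\infty$. Given $x=o(N)$, take $K=(N/(1+|x|))^{1/2}$ to conclude that $\int|(\bar\lambda\alpha)^x-1|^2d\nu\to0$.
\end{proof}

\noindent A \emph{canonical pair} consists of sequences $a,b\in\Xi_j$ and $N_a,N_b\to\infty$ such that
\[
\omega(a,b)=e^{2\pi i\theta},\qquad\theta N_aN_b\to1 .
\]
For a sequence $\lambda=(\lambda_1,\lambda_2)\in\T^2$ put $E_\lambda=E(a,N_a,\lambda_1)\cap E(b,N_b,\lambda_2)$.

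\begin{proposition}\label{pair}
There are a canonical pair and a sequence $\lambda$ such that $f$ is not orthogonal to $E_\lambda$.
\end{proposition}

\subsection{Proof of Proposition \ref{pair}}

\subsubsection{A finite-dimensional subspace:} Take $X$ from Proposition \ref{localize}. Let $\Phi_j$ be the average, over $z\in X$, of the projections onto $D(z)f_j$. It is positive and has trace one, so for each $\eta>0$ it is within $\eta$ of an operator of rank at most $1/\eta$. The induced operator $\Phi$ on $\cH$ is therefore compact. Also $\langle\Phi f,f\rangle=\lim\E_Xr>0$. So $\Phi$ has an eigenspace $E$, of finite dimension $m$, that is not orthogonal to $f$.

Conjugation by $D(h)$, $h\in H$, fixes $\Phi_j$. Conjugation by $D(v_i)^x$ changes it by $O(|x|/N_i)$ in norm. Hence $E$ is preserved by $D(h)$ for all sequences $h\in H$, and by $D(v_i)^x$ for all $x=o(N_i)$. Taking determinants of commutators on $E$, we obtain
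\begin{equation}\label{det}
\omega(h,v_i)^m\to1,\qquad\omega(v_i,v_l)^{mxy}\to1\qquad(h\in H,\ x=o(N_i),\ y=o(N_l)).
\end{equation}

\subsubsection{The commutators are small:} Put $w_i=mv_i$. A nontrivial character takes some value with nonpositive real part, so \eqref{det} shows that $w_i\in H^\perp$ for most $j$. Next write $\omega(v_i,v_l)^m=e^{2\pi i\theta}$ with $|\theta|\leq1/2$. We claim that $K=|\theta|N_iN_l$ is bounded.

Suppose not. Start from $x=y=1$ and double one variable at a time, for as long as $x\leq\max(1,N_i/\sqrt K)$ and $y\leq\max(1,N_l/\sqrt K)$. The number $xy|\theta|$ starts at most $1/2$ and ends above $1/4$. So at some stage it lies in $(1/4,1/2]$, which contradicts \eqref{det}.

Thus $\omega(w_i,w_l)=e^{2\pi i\theta_{il}}$, where $\beta_{il}=\lim\theta_{il}N_iN_l$ is finite. In particular $D(w_i)^x$ and $D(w_l)^y$ commute on $\cH$ when $x=o(N_i)$ and $y=O(N_l)$.

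Let $I=H\cap H^\perp$. The operators $D(h)$, $h\in I$, and $D(w_i)^x$, $x=o(N_i)$, commute and preserve $E$. They have a unit joint eigenvector $e\in E$ with $\langle e,f\rangle\neq0$. By Lemma \ref{freq}, $e\in\bigcap_iE(w_i,N_i,\lambda_i)$ for suitable $\lambda_i$. This intersection is preserved by the groups $\rho_i(t)=(\bar\lambda_iD(w_i))^{\lfloor tN_i\rfloor}$, and
\[
\rho_i(t)\rho_l(t')=e^{2\pi i\beta_{il}tt'}\rho_l(t')\rho_i(t).
\]

\subsubsection{The commutators do not all vanish:} Suppose every $\beta_{il}$ is zero. Then $\rho(y)=\prod_i\rho_i(y_i)$ is a strongly continuous representation of $\R^s$ that commutes with $D(I)$. Fix an integer $T\geq1$. By the spectral theorem, the closed span of $\rho(\R^s)e$ contains a unit vector $e'$ whose spectral support is so small that $|\langle e',\rho(y)e'\rangle|\geq1/2$ on $[-T,T]^s$. Like $e$, it is an eigenvector of every $D(h)$, $h\in I$. So $|V(e',e')|\geq1/2$ on the ultraproduct of the sets
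\[
I+\Big\{\sum_ix_iw_i:|x_i|\leq TN_i\Big\}.
\]
By \eqref{radical} and \eqref{adm}, $[H:I]$ is bounded and $\lim\mu(X)>0$. By properness, these sets therefore have limiting measure at least $cT^s$, with $c>0$ independent of $T$. For large $T$ this contradicts \eqref{bessel}.

Since $\beta$ is antisymmetric, some $\beta_{il}$ is positive. Take $a=w_i$, $b=w_l$, $N_a=N_i$, $N_b=N_l/\beta_{il}$ and $\lambda=(\lambda_i,\lambda_l)$. Then $e\in E_\lambda$. \qed

\section{Reduction to Young's inequality}

\noindent Fix a canonical pair. Let $\Gamma$ be the group of integer sequences $x=(x_1,x_2)$ with $x_1=o(N_a)$ and $x_2=o(N_b)$. On $E_\lambda$, the operator $D(a)^{x_1}D(b)^{x_2}$ is multiplication by $\lim\lambda_1^{x_1}\lambda_2^{x_2}$, which is a character of $\Gamma$. Two sequences $\lambda,\lambda'$ give the same character exactly when
\[
\lambda_1-\lambda_1'=O(1/N_a),\qquad\lambda_2-\lambda_2'=O(1/N_b).
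\]
(If $\lambda_1/\lambda_1'=e^{2\pi i\alpha}$ with $|\alpha|\leq1/2$ and $|\alpha|N_a\to\infty$, test with $x_1=\lfloor1/(2|\alpha|)\rfloor$.)

Let $\Delta$ be the group of these characters, written additively, and write $E_\chi$, $\chi\in\Delta$, for the corresponding spaces. They are mutually orthogonal. Let $[z]\in\Delta$ be the character given by $(\omega(a,z),\omega(b,z))$. Then $D(z)E_\chi=E_{\chi+[z]}$, so
\[
\cH_1=\bigoplus_{\chi\in\Delta}E_\chi
\]
is invariant. In this section $f,g$ denote arbitrary vectors.

\begin{proposition}\label{young}
Let $\cK\subset\cH_1$ be an invariant subspace and $f,g\in\cK$.
\begin{enumerate}
\item If $p>2$, then $\|V(f,g)\|_p\leq\Lambda_p\|f\|\|g\|$.
\item If $1<p<2$ and $\|V(h,k)\|_2=\|h\|\|k\|$ for all $h,k\in\cK$, then $\|V(f,g)\|_p\geq\Lambda_p\|f\|\|g\|$.
\end{enumerate}
\end{proposition}

\noindent We prove both parts together. The symbol $\preceq$ means $\leq$ if $p>2$ and $\geq$ if $p<2$. Let $1/p+1/q=1$. The sharp Hausdorff-Young inequality \cite{Bec}, and the sharp Young inequality and its converse \cite{Bec,BL}, state that for $c\in L^1(\R)$ and nonnegative $\alpha,\beta\in L^2(\R)$,
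\begin{equation}\label{classical}
\|\hat c\|_p\preceq A_p\|c\|_q,\qquad
\Big(\int_\R\|\alpha\,\beta(\cdot-x)\|_q^p\,dx\Big)^{1/p}\preceq Y_p\|\alpha\|_2\|\beta\|_2,
\end{equation}
with equality when $c$ and $\alpha=\beta$ are real Gaussians. Evaluating at Gaussians gives $A_pY_p=\Lambda_p$. This is Lieb's proof of his inequality \cite{Lieb}, and we run it with vector-valued functions.

The projection onto $\cK$ commutes with every $D(z)$, so it preserves each $E_\chi$. From now on $E_\chi$ stands for $E_\chi\cap\cK$.

\subsection{One frequency}\label{one}

Let $f\in E_\chi$ and $g\in E_{\chi'}$. If no $z$ has $[z]=\chi-\chi'$, then $V(f,g)=0$; in part (2) this forces $\|f\|\|g\|=0$. Otherwise we may replace $g$ by $D(z)g$, which only translates $|V(f,g)|$. So assume $\chi'=\chi$. Then $V(f,g)$ is supported on the measurable subgroup $\Xi_0=\{z:[z]=0\}$.

Choose $\lambda$ representing $\chi$. The one-parameter groups $\rho_a,\rho_b$ that $a,b$ define on $E_\chi$ satisfy $\rho_a(\xi)\rho_b(x)=e^{2\pi ix\xi}\rho_b(x)\rho_a(\xi)$. By the Stone-von Neumann theorem, $E_\chi=L^2(\R)\otimes\mathcal{M}$ for a Hilbert space $\mathcal{M}$, and $\rho_a(\xi)\rho_b(x)=\rho(x,\xi)\otimes1$, where
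\[
\rho(x,\xi)h(t)=e^{2\pi i\xi t}h(t-x).
\]
For $z\in\Xi_0$ write $\omega(a,z)=e^{2\pi i\zeta_1/N_a}$ and $\omega(b,z)=e^{-2\pi i\zeta_2/N_b}$ with $\zeta_1,\zeta_2$ bounded, and let $\zeta(z)=\lim(\zeta_1,\zeta_2)$. This is a measurable homomorphism from $\Xi_0$ to $\R^2$. The operators $D(z)$ and $\rho(\zeta(z))\otimes1$ have the same commutators with $\rho_a$ and $\rho_b$. Since $\rho$ is irreducible,
\[
D(z)=\rho(\zeta(z))\otimes\tau(z)\qquad\text{on }E_\chi
\]
for a unitary operator $\tau(z)$ on $\mathcal{M}$. Testing against a Gaussian in the first factor shows that the matrix coefficients of $\tau$ are measurable and have $\sigma$-finite support.

For $y=(x,\xi)\in\R^2$ let $\iota(y)=\lfloor\xi N_a\rfloor a+\lfloor xN_b\rfloor b\in\Xi_0$. Then $\zeta(\iota(y))=y$, and $D(\iota(y))$ is a unimodular multiple of $\rho(y)\otimes1$. Let $Z=\zeta^{-1}([0,1)^2)$, so that $\int1_Z(z-\iota(y))\,dy=1$ for every $z\in\Xi_0$. For any $\ell\geq1$, Tonelli's theorem and translation invariance give
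\begin{equation}\label{fubini}
\begin{aligned}
\|V(f,g)\|_\ell^\ell&=\int_{\R^2}\int_Z|V(f,g)(z+\iota(y))|^\ell\,d\mu(z)\,dy\\
&=\int_Z\int_{\R^2}|\langle f,(\rho(y)\otimes\tau(z))g\rangle|^\ell\,dy\,d\mu(z).
\end{aligned}
\end{equation}
Here $|V(f,g)(z+\iota(y))|$ is measurable in $z$ and continuous in $y$. So it is jointly measurable, and it vanishes for $z$ outside a $\sigma$-finite set.

Take $\ell=2$ and elementary tensors in \eqref{fubini}. By \eqref{bessel} and Moyal's identity on $\R$, the function $\langle k,\tau(\cdot)k'\rangle$ has $L^2(Z)$ norm at most $\|k\|\|k'\|$, with equality in part (2). It is also bounded pointwise by $\|k\|\|k'\|$. Hence
\begin{equation}\label{fiber}
\|\langle k,\tau(\cdot)k'\rangle\|_{L^p(Z)}\preceq\|k\|\|k'\|\qquad(k,k'\in\mathcal{M}).
\end{equation}

Now regard $f,g$ as $\mathcal{M}$-valued functions, with fiber norms $\alpha(t)=\|f(t)\|$ and $\beta(t)=\|g(t)\|$. The inner product in \eqref{fubini} is the Fourier transform, at $\xi$, of the multiplicative derivative
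\[
c_{x,z}(t)=\langle f(t),\tau(z)g(t-x)\rangle .
\]
Therefore
\begin{align*}
\|V(f,g)\|_p^p&\preceq A_p^p\int_\R\int_Z\Big(\int_\R|c_{x,z}(t)|^q\,dt\Big)^{p/q}d\mu(z)\,dx\\
&\preceq A_p^p\int_\R\Big(\int_\R\alpha(t)^q\beta(t-x)^q\,dt\Big)^{p/q}dx
\preceq\Lambda_p^p\|f\|^p\|g\|^p .
\end{align*}
The first and last steps are \eqref{classical}. The second is Minkowski's inequality in $L^{p/q}(Z)$, which reverses for nonnegative functions when $p/q<1$, followed by \eqref{fiber}.

\subsection{Several frequencies}

Write $f=\sum f_\chi$ and $g=\sum g_\chi$, where $\chi$ runs over a countable set $S\subset\Delta$. Let $Q$ be the closure of $\{(\chi(x))_{\chi\in S}:x\in\Gamma\}$ in $\T^S$. It is a compact metrizable group, and the coordinate functions are distinct characters of $Q$. For $\kappa\in Q$ let $f^\kappa=\sum\kappa_\chi f_\chi$.

By Fatou's lemma, $\kappa\mapsto\|V(f^\kappa,g)\|_p$ is lower semicontinuous. It is invariant under the dense image of $\Gamma$, because $\mu$ is translation invariant. So it is constant. Averaging over $Q$ and using the Hausdorff-Young inequality on $Q$, we get
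\[
\|V(f,g)\|_p^p\preceq\int\Big(\sum_\chi|V(f_\chi,g)|^q\Big)^{p/q}d\mu .
\]
The function $V(f_\chi,g_{\chi-\delta})$ equals $V(f_\chi,g)$ where $[z]=\delta$, and vanishes elsewhere. So Minkowski's inequality and Subsection \ref{one} give
\[
\|V(f,g)\|_p^p\preceq\Lambda_p^p\sum_\delta\|w_\delta\|_{\ell^q}^p,\qquad w_\delta(\chi)=\|f_\chi\|\|g_{\chi-\delta}\| .
\]
We may assume $\|f\|=\|g\|=1$. Then $\|w_\delta\|_{\ell^1}\leq1$, and H\"older's inequality gives $\|w_\delta\|_{\ell^q}^p\preceq\|w_\delta\|_{\ell^2}^2$. Since $\sum_\delta\|w_\delta\|_{\ell^2}^2=1$, Proposition \ref{young} follows. \qed

\section{Conclusion for finite groups}\label{concl}

\noindent Given a sequence as in Section \ref{loc}, take $\cH_1$ from the canonical pair of Proposition \ref{pair}. For $h\in\cH$ write $h=h'+h''$, with $h'\in\cH_1$ and $h''\perp\cH_1$. Then $f'\neq0$. By invariance,
\begin{equation}\label{split}
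V(h',k'')=V(h'',k')=0,\qquad V(h,k)=V(h',k')+V(h'',k'').
\end{equation}

\subsection{The case $p>2$}

Define
\[
\Theta=\inf_{\eta>0}\sup\{\|V(f,g)\|_p:\|f\|=\|g\|=1,\ F(f)\leq\eta\},
\]
where the supremum runs over all finite abelian groups. We must show $\Theta\leq\Lambda_p$. Suppose otherwise, and choose a sequence with $F(f_j)\to0$ and $\|V(f_j,g_j)\|_p\to\Theta$.

Let $\mathcal{S}\subset\cH$ be the set of sequences of stabilizer states. Then $f\perp\mathcal{S}$. By the definition of $\Theta$, we have $\|V(h,k)\|_p\leq\Theta\|h\|\|k\|$ whenever $h\perp\mathcal{S}$. For $s\in\mathcal{S}$, \eqref{split}, Proposition \ref{young} and \eqref{trivial} give
\[
1=\|V(s,s)\|_p\leq\Lambda_p\|s'\|^2+\|s''\|^2 .
\]
As $\Lambda_p<1$, this forces $s'=0$. So $f'\perp\mathcal{S}$, and then $f''\perp\mathcal{S}$. Consequently
\[
\Theta=\|V(f,g)\|_p\leq\Lambda_p\|f'\|\|g'\|+\Theta\|f''\|\|g''\|\leq(\Lambda_p^2\|f'\|^2+\Theta^2\|f''\|^2)^{1/2}<\Theta,
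\]
a contradiction.

\subsection{The case $1<p<2$}

Suppose $F(f_j)\to0$ and $\sup_j\|V(f_j,g_j)\|_p<\Lambda_p$. Then $\int_{\{u\leq t\}}u^2\leq\Lambda_p^pt^{2-p}$ for every $j$. By the Cauchy-Schwarz inequality, small values of $u$ contribute uniformly little to \eqref{moyal}. So that identity passes to the limit:
\begin{equation}\label{limmoyal}
\int V(f,g)\overline{V(h,k)}\,d\mu=\langle f,h\rangle\langle k,g\rangle\qquad(h,k\in\cH).
\end{equation}
Taking $(h,k)=(f',g'')$ gives $\|f'\|^2\|g''\|^2=0$, so $g\in\cH_1$. Let $\cK\subset\cH_1$ be the invariant subspace generated by $g$. If $h\perp\cK$, then $V(h,g)=0$, and \eqref{limmoyal} gives $h\perp f$. Thus $f\in\cK$. By symmetry $g$ lies in the invariant subspace generated by $f$, which is therefore also $\cK$.

The proof of \eqref{limmoyal} applies equally to $D(z)f$ and $D(z')g$. By linearity and \eqref{bessel}, the identity holds with $f,g$ replaced by any two vectors of $\cK$. So Proposition \ref{young}(2) applies, and
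\[
\Lambda_p\leq\|V(f,g)\|_p\leq\lim\|V(f_j,g_j)\|_p<\Lambda_p .
\]
This contradiction completes the proof of Theorem \ref{seq}. \qed

\subsection{Sharpness}\label{sharp}

Cut off a Gaussian smoothly and normalize it. This gives a real, even unit vector $\psi\in C_c^\infty(\R)$ with $\|V(\psi,\psi)\|_p$ as close to $\Lambda_p$ as we wish. Let $P$ be a large prime and $R=\sqrt P$. Define $f$ on $\Z/P\Z$ by $f(t)=R^{-1/2}\psi(t/R)$ for $|t|<P/2$. Then $\|f\|_2\to1$. By Poisson summation, for $|x|,|\xi|<P/2$,
\[
V(f,f)(x,\xi)=\sum_{l\in\Z}V(\psi,\psi)(x/R,\ \xi/R+lR).
\]
Both sides vanish unless $x=O(R)$, and the terms with $l\neq0$ sum to $O(R^{-10})$. Up to a vanishing error, $\|V(f,f)\|_p^p$ is thus a Riemann sum for $\|V(\psi,\psi)\|_p^p$.

A stabilizer state on $\Z/P\Z$ is a point mass or has constant modulus. Hence $F(f)\leq\max(\|f\|_\infty^2,\|f\|_1^2/P)=O(1/R)$. Since $f=\tilde f$, this proves the sharpness of the thresholds in Theorem \ref{main} and in Corollaries \ref{corU3} and \ref{corH}. \qed

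\begin{remark}
The stabilizer R\'enyi entropy \cite{LOH} is $M_\alpha(f)=(1-\alpha)^{-1}\log\int r^\alpha\,d\mu$. For $1/2\leq\alpha<\infty$, Theorem \ref{main} says that $M_\alpha(f)\leq\frac{\log\alpha}{\alpha-1}-\epsilon$ implies $F(f)\geq c(\alpha,\epsilon)$. The limiting case $\alpha=1$ follows too, because $M_\alpha$ is nonincreasing in $\alpha$.
\end{remark}

\section{Extension to Euclidean spaces}\label{ext}

\noindent We prove Theorem \ref{euc}, and may assume $\epsilon\leq1$. Put $d=2n$. Now $\omega=e^{2\pi i\sigma}$, where $\sigma$ is the symplectic form on $\R^d$. The relations \eqref{moyal}--\eqref{conv} and Lemma \ref{level} hold with the same proofs, and $u$ is continuous. The next lemma replaces \eqref{parseval}.

\begin{lemma}\label{segment}
Fix $k\in\R^d$ and $0<\eta\leq1$. As $z$ ranges over the points with $\int_{-1/2}^{1/2}u(z+\tau k)^2d\tau\geq\eta$, the values $\sigma(k,z)$ lie in $O(1/\eta)$ unit intervals.
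\end{lemma}

\begin{proof}
Up to scalars, $\tau\mapsto D(\tau k)$ is a one-parameter group $\int e^{2\pi i\tau y}d\Pi(y)$. Let $\nu_f,\nu_g$ be the spectral measures of $f,g$, and put $\kappa(S)=\langle\Pi(S)f,D(z)g\rangle$. Then $u(z+\tau k)=|\hat\kappa(\tau)|$ and $|\kappa(S)|^2\leq\nu_f(S)\nu_g(S-\sigma(k,z))$. By Plancherel's theorem,
\[
\int_{-1/2}^{1/2}|\hat\kappa|^2\leq3\int|\kappa([y,y+1])|^2dy\leq3(\nu_f\times\nu_g)\{|y-y'-\sigma(k,z)|\leq1\}.
\]
So at most $3/\eta$ of the values in question have pairwise distances greater than $2$.
\end{proof}

\subsection{Alignment of a super-level set}

Take the open set $A=\{u>t\}$ from Lemma \ref{level} with $K=2^{d+2}$. Let
\[
A_\delta=\{z\in\delta\Z^d:z+[-\delta,\delta]^d\subset A\}.
\]
Then $\delta^d|A_\delta|\to\mu(A)$ as $\delta\to0$, and $\delta^d|A_\delta+A_\delta|\leq\mu(A+A)$. For small $\delta$, Lemma \ref{bilu} with $m=d+1$ places $A_\delta$ in a $4$-proper progression \eqref{prog}. It has $H=\{0\}$, rank at most $C_n$, and size at most $C_n|A_\delta|$. At most $d+1$ of its sides are \emph{long}, meaning $N_i>N_*$. The large constant $N_*=N_*(n,\epsilon)$ is fixed below.

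Take $\delta$ so small that $A_\delta$ contains a translate of $\delta\{0,\dots,M\}^d$ with $M>2N_*+2d$. By properness, the coordinate map preserves additive quadruples, so it is affine on this cube. Its linear part $J:\delta\Z^d\to\Z^s$ satisfies $\varphi J=\mathrm{id}$ and $J(\delta e_i)\in(2/M)B$. Thus the short coordinates of $J$ vanish. Extend $\varphi$ and $J$ to real linear maps. Then $J([-\delta,\delta]^d)\subset B$.

Fix the short coordinates at their most frequent value on $A_\delta$, and change $z_0,s,B$ accordingly. Now $s\leq d+1$, and there is a set $\tilde A\subset B\cap\Z^s$ such that
\[
z_0+\varphi(\tilde A)\subset A_\delta,\qquad|\tilde A|\geq c_n|B\cap\Z^s|,\qquad\delta^d|\tilde A|\geq c(n,\epsilon,N_*).
\]
We claim that
\begin{equation}\label{bounded}
|\sigma(\varphi x,\varphi x')|\leq C(n,\epsilon)\qquad(x,x'\in B).
\end{equation}

Let $Y=J(\R^d)$, $y\in Y\cap B$ and $k=\varphi(y)$. For $|\tau|\leq1/2$, let $k_\tau\in\delta\Z^d$ be nearest to $\tau k$. Every $x\in\tilde A-Jk_\tau$ lies in $3B\cap\Z^s$ and satisfies $z_0+\varphi(x)+\tau k\in A$. Hence
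\[
\E_{x\in3B\cap\Z^s}\int_{-1/2}^{1/2}u(z_0+\varphi(x)+\tau k)^2d\tau\geq c_nt^2 .
\]
By Lemma \ref{segment}, $\sigma(k,\varphi x)$ lies in a single unit interval for a proportion $c'=c'(n,\epsilon)$ of these $x$. This constant does not depend on $N_*$, and we take $N_*\geq1/c'$. On some line parallel to the $i$th axis, two such points are at distance at least $c'N_i$. So $N_i|\sigma(k,v_i)|\leq1/c'$ for every $i$. This proves \eqref{bounded} when $x\in Y$.

In general, write $Y=\ker\ell$ for a linear functional $\ell$, possibly zero. We may assume $|\ell(x)|\leq|\ell(x')|$. Then $x=\alpha x'+y$ with $|\alpha|\leq1$ and $y\in Y\cap2B$. Since $\sigma$ is alternating, \eqref{bounded} follows.

\subsection{Production of a Gaussian}

The form $\sigma$ is bounded on the symmetric convex body $\varphi(2B)$, and $u^2$ has mass at least $t^2\delta^d|\tilde A|\geq c$ on $z_0+\varphi(2B)$. By John's theorem, this body lies in an ellipsoid on which $\sigma$ is still bounded by $C(n,\epsilon)$. By Williamson's theorem, a linear symplectic map takes the ellipsoid to $\{\sum(x_i^2+\xi_i^2)/R_i^2\leq1\}$. Necessarily $R_i^2\leq C(n,\epsilon)$.

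Apply the corresponding metaplectic operator to $f$ and $g$; it preserves the unit Gaussians. Then $u^2$ has mass at least $c$ on a ball of bounded radius. For $\gamma(t)=2^{n/4}e^{-\pi|t|^2}$, taking Fourier transforms with \eqref{ft} shows that
\[
u^2*e^{-\pi|\cdot|^2}=|V(f,\gamma)|^2*|V(\gamma,g)|^2 .
\]
The left side is at least $c(n,\epsilon)$ at the center of the ball. The right side is at most $\sup_z|\langle f,D(z)\gamma\rangle|^2$. This proves the first assertion.

\subsection{Sharpness}

Let $n=1$, take $\psi$ as in Subsection \ref{sharp} with $p=1$, and put
\[
f(t)=\sum_{m\in\Z}\psi(m/R)\psi(R(t-m)).
\]
Then $f=\tilde f$, and $\|f\|_2\to1$ as $R\to\infty$. For large $R$, $l\in\Z$ and $|x|\leq1/2$,
\[
V(f,f)(l+x,\xi)=h_l(\xi)\,V(\psi,\psi)(Rx,\xi/R),\qquad
h_l(\xi)=\frac1R\sum_m\psi\Big(\frac mR\Big)\psi\Big(\frac{m-l}R\Big)e^{-2\pi im\xi}.
\]
The function $h_l$ has period one, and $\sum_l\int_0^1|h_l|\to\|V(\psi,\psi)\|_1$ by Poisson summation. The Riemann sums $\sum_{k\in\Z}\int|V(\psi,\psi)(Rx,(\xi+k)/R)|\,dx$ have the same limit, uniformly in $\xi$. So $\|V(f,f)\|_1\to\|V(\psi,\psi)\|_1^2$, which is as close to $4$ as we wish.

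The function $f$ is bounded, and is supported in intervals of length $O(1/R)$ about the integers. Let $\gamma$ be a unit Gaussian. Since $|\gamma|^2$ is unimodal, it has mass $O(1/R)$ on the union of these intervals once the two nearest its peak are removed. On those two, $|f|^2$ has mass $O(1/R)$. Hence $|\langle f,\gamma\rangle|=O(R^{-1/2})$, uniformly in $\gamma$.

For $n>1$, tensor $f$ with the standard Gaussian on $\R^{n-1}$. This multiplies $\|V(f,f)\|_1$ by $2^{n-1}$. It does not increase the largest correlation with a unit Gaussian, because a partial inner product of unit Gaussians is a Gaussian of norm at most one. The proof of Theorem \ref{euc} is complete. \qed

\end{document}
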